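\documentclass[12pt]{amsart}
\usepackage[left=1in,right=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathsf{T}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[The elliptic law at optimal sparsity]{Sparse elliptic random matrices at optimal sparsity and at bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $n\times n$ random matrices whose mirrored entries are correlated and whose entries are each retained with probability $p_n$. We prove the elliptic law under the necessary condition $np_n\to\infty$, assuming two moments and no smoothness of the entries. At the same sparsity, the spectrum remains universal after adding any deterministic matrix of Hilbert--Schmidt norm $O(\sqrt n)$. When $np_n$ tends to a positive constant, we show that the empirical spectral measure converges in probability to a deterministic limit. These results settle both conjectures of Carpenter and O'Rourke, whose elliptic law requires $np_n\geq n^{\omega(1)/\log\log n}$.
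\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The empirical spectral measure (ESM) of a complex $n\times n$ matrix $M$ with eigenvalues $\lambda_1,\dots,\lambda_n$ is
\[
\mu_M=\frac1n\sum_{i=1}^n\delta_{\lambda_i}.
\]
If the entries of $M$ are i.i.d.\ with mean zero and variance one, the circular law says that $\mu_{n^{-1/2}M}$ approaches the uniform measure on the unit disk. Tao and Vu \cite{TV} proved it in this generality, and its history is told in \cite{BC}. We ask what happens when the entries at $(i,j)$ and $(j,i)$ are dependent and almost all entries are zero.

\subsection{Background and setup}

\subsubsection{Elliptic random matrices}
For $\rho\in\C$ with $|\rho|\le1$, let $\mu_\rho$ be the law of $w+\rho\overline w$, where $w$ is uniform on the unit disk. If $|\rho|<1$, this is the uniform measure on the filled ellipse with semiaxes $1\pm|\rho|$, rotated by $\frac12\arg\rho$. If $|\rho|=1$, it is a rotated semicircle law. The appearance of $\mu_\rho$ for dense matrices with correlated mirrored entries goes back to Girko \cite{Girko}, and was established for broad classes of entries by Naumov \cite{Naumov} and by Nguyen and O'Rourke \cite{NO}. Recently Han and Song \cite{HS} proved an elliptic law for all symmetric doubly stochastic variance profiles whose largest entry tends to zero. They assume bounded densities and a mixed fourth moment. Their theorem does not cover Bernoulli sparsification, which puts an atom in the entry law and may produce zero rows.

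\subsubsection{Sparse random matrices}
Suppose the entries of an i.i.d.\ matrix are kept independently with probability $p_n$. Rudelson and Tikhomirov \cite{RT} proved the circular law for real entries whenever $np_n\to\infty$, and Sah, Sahasrabudhe and Sawhney \cite{SSS1} gave another proof which allows complex entries. The latter authors also showed that i.i.d.\ Bernoulli$(c/n)$ matrices have a limiting ESM \cite{SSS2}, and He and Huang \cite{HH} found the limit for random regular digraphs of fixed degree. These works concern shifts by multiples of the identity. With a general deterministic summand, universality was proved by Wood \cite{Wood} for $np_n=n^\alpha$, where $\alpha>0$ is fixed.

\subsection{Definitions and setup}

We use the model of Carpenter and O'Rourke \cite{CO}, with slightly weaker hypotheses.

\begin{defn}[Sparse elliptic model]\label{def:model}
Let $\xi_1,\xi_2$ be possibly dependent complex random variables of mean zero and variance one. For each $n$, let $(\eta_1,\eta_2)$ be a pair of Bernoulli$(p_n)$ variables, $p_n\in(0,1]$, independent of $(\xi_1,\xi_2)$ and such that
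\[
r_n:=p_n^{-1}\P(\eta_1=\eta_2=1)\to r\in[0,1].
\]
Let $X_n=(X_{ij})$ be the $n\times n$ matrix in which the pairs $(X_{ij},X_{ji})$, $i<j$, are independent copies of $(\eta_1\xi_1,\eta_2\xi_2)$. The diagonal entries are independent of these pairs and of one another. Each is a Bernoulli$(p_n)$ variable times an independent copy of a fixed square-integrable variable. We put $\rho:=r\,\E[\xi_1\xi_2]$, and call the model \textbf{nondegenerate} if
\[
r\,|\E[\xi_1\overline{\xi_2}]|<1.
\]
\end{defn}

In the notation of \cite{CO}, $r=\tau+p$. The main theorem there is as follows.

\begin{thm}[Carpenter--O'Rourke]\label{thm:CO}
Assume that $|\E[\xi_1\overline{\xi_2}]|<1$, $|\E[\xi_1\xi_2]|<1$, and $np_n\ge n^{q_n}$ with $q_n\log\log n\to\infty$. Let $F_n$ be deterministic matrices with
\begin{equation}\label{eq:F}
\rank F_n=o(n),\qquad \norm{F_n}_{HS}^2=O(n^2p_n).
\end{equation}
Then the ESM of $(np_n)^{-1/2}(X_n+F_n)$ converges weakly in probability to $\mu_\rho$.
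\end{thm}

They conjectured that $np_n\to\infty$ is enough in this theorem, and that a deterministic limit also exists when $p_n=c/n$.

\subsection{Main results}

Our main theorem proves the first conjecture, with the perturbation $F_n$ included.

\begin{thm}\label{thm:main}
Let $(X_n)$ be a nondegenerate sparse elliptic model with $np_n\to\infty$, and let $F_n$ be deterministic matrices satisfying \eqref{eq:F}. Then the ESM of $(np_n)^{-1/2}(X_n+F_n)$ converges weakly in probability to $\mu_\rho$.
\end{thm}

The rank condition serves only to identify the limit. Without it we have universality.

\begin{thm}\label{thm:univ}
Let $(X_n)$ and $(X_n')$ be nondegenerate sparse elliptic models with the same $\rho$, and with $np_n\to\infty$ and $np_n'\to\infty$. For any deterministic matrices $D_n$ with $\norm{D_n}_{HS}^2=O(n)$,
\[
\mu_{(np_n)^{-1/2}X_n+D_n}-\mu_{(np'_n)^{-1/2}X'_n+D_n}\to0\quad\text{weakly in probability.}
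\]
\end{thm}

To our knowledge, this is new even for independent entries, where it extends the range of \cite{Wood} to $np_n\to\infty$. The next theorem proves the second conjecture.

\begin{thm}\label{thm:super}
Let $(X_n)$ be a nondegenerate sparse elliptic model with $np_n\to c\in(0,\infty)$. There is a deterministic probability measure $\mu^{(c)}$, depending only on $c$, $r$ and the law of $(\xi_1,\xi_2)$, such that $\mu_{X_n}\to\mu^{(c)}$ weakly in probability.
\end{thm}

\begin{remark}
Nondegeneracy fails only if $r=1$ and $\xi_2$ is a constant multiple of $\xi_1$, as for complex symmetric matrices. That case is excluded in \cite{CO}, and we do not treat it.
\end{remark}

\subsection{Corollaries and conjectures}

The sparsity condition in Theorem \ref{thm:main} cannot be weakened.

\begin{cor}
For a nondegenerate model, $\mu_{(np_n)^{-1/2}X_n}\to\mu_\rho$ weakly in probability if and only if $np_n\to\infty$.
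\end{cor}
\begin{proof}
If $np_n$ is bounded along a subsequence, then the expected proportion $(1-p_n)^n$ of zero columns is bounded below along it. So is the expected mass of the ESM at $0$, whereas $\mu_\rho$ has no atom. The converse is Theorem \ref{thm:main}.
\end{proof}

The two regimes also match as the degree grows.

\begin{cor}
As $c\to\infty$, the image of $\mu^{(c)}$ under $w\mapsto w/\sqrt c$ converges weakly to $\mu_\rho$.
\end{cor}
\begin{proof}
Given $c_k\to\infty$, take $r_n=r$ and $p_n=c_k/n$ for $n_k\le n<n_{k+1}$. By Theorem \ref{thm:super}, we may choose $n_k$ so large that $\mu_{X_{n_k}}$ has expected bounded Lipschitz distance at most $1/k$ from $\mu^{(c_k)}$. Now apply Theorem \ref{thm:main}.
\end{proof}

We conjecture that all three theorems hold for degenerate models as well.

\section{Preliminaries and outline of proof}

\subsection{Definitions and notation}
Write $[n]=\{1,\dots,n\}$, $d=np_n$ and $\log^\pm x=\max(\pm\log x,0)$. The positive constants $C,c'$ may change between lines and do not depend on $n$, which is always large. \emph{With high probability} means with probability $1-o(1)$. For a vector $v$, let $v_1^*\ge v_2^*\ge\cdots$ be the moduli of its coordinates in decreasing order, and let $v_S$ be its projection on the coordinate subspace $\C^S$.

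An $m\times m$ matrix $M$ has singular values $\sigma_1(M)\ge\dots\ge\sigma_m(M)$, with empirical measure $\nu_M$. We set
\[
\Pi_h(M)=\prod_{i\le m-h}\sigma_i(M),\qquad \Lambda_k(M)=\sum_{i>m-k}\log^-\sigma_i(M).
\]
We use interlacing freely. In particular, a rank one perturbation, or the deletion of a row together with a column, changes the number of singular values below a given level by at most one.

A pair $\{i,j\}$ is \emph{open} if one of its two Bernoulli variables is nonzero, which has probability $p_n(2-r_n)$. Let $\zeta=(\zeta_1,\zeta_2)$ have the law of $(\eta_1\xi_1,\eta_2\xi_2)$ given that $(\eta_1,\eta_2)\ne0$. This law converges in total variation to a centered law, whose covariance matrix is positive definite by nondegeneracy. By compactness there is $\kappa>0$ such that, for an independent copy $\zeta'$,
\begin{equation}\label{eq:nondeg}
\P\big(|\alpha_1(\zeta_1-\zeta_1')+\alpha_2(\zeta_2-\zeta_2')|\ge\kappa\big)\ge\kappa\quad\text{whenever }\max(|\alpha_1|,|\alpha_2|)\ge1.
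\end{equation}
Decreasing $\kappa$, we can associate to each of the two laws of an off-diagonal entry $X_{ij}$ sets $\Omega_0,\Omega_1\subseteq\{|w|\le1/\kappa\}$ such that
\begin{equation}\label{eq:Omega}
\operatorname{dist}(\Omega_0,\Omega_1)\ge\kappa,\qquad\P(X_{ij}\in\Omega_0)\ge\kappa,\qquad\P(X_{ij}\in\Omega_1)\ge\kappa p_n.
\end{equation}
For $p_n\le1/2$, take $\{0\}$ and an annulus. For $p_n>1/2$, take small disks around two points in the support of $\xi_1$ or $\xi_2$, as appropriate.

\subsection{Preliminary techniques}
We use Girko's Hermitization with a random shift. Fix any disk, let $z$ be uniform on it, and let $z$ be independent of the random matrices. Since $\log|\cdot|$ is locally square integrable, every fixed $m\times m$ matrix $M$ satisfies
\begin{equation}\label{eq:monic}
\E\big(\log^-|\det(M-z)|\big)^2\le Cm^2,\qquad\sum_{i\le k}\log^+\sigma_i(M)\le\sqrt k\,\norm M_{HS},
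\end{equation}
the second bound being Cauchy--Schwarz. Consequently, if $\E\norm{A_n}_{HS}^2=O(n)$, then $\Lambda_n(A_n-z)/n$ is bounded in $L^2$. We call such a sequence $(A_n)$ \emph{regular} if, for every disk,
\begin{equation}\label{eq:UI}
\lim_{t\to0}\limsup_{n\to\infty}\E\int\log^+(t/s)\,d\nu_{A_n-z}(s)=0.
\end{equation}
The following is a variant of \cite[Lemma 4.3]{BC}.

\begin{lem}[Hermitization]\label{lem:herm}
Let $(A_n)$ and $(A_n')$ be regular. In the sense of weak convergence in probability:
\begin{enumerate}[label=(\roman*)]
\item if $\nu_{A_n-w}-\nu_{A_n'-w}\to0$ for all $w\in\C$, then $\mu_{A_n}-\mu_{A_n'}\to0$;
\item if $\nu_{A_n-w}$ has a deterministic limit $\nu_w$ for all $w\in\C$, then $\mu_{A_n}$ tends to a probability measure determined by $(\nu_w)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $f\in C_c^\infty(\C)$ we have
\[
\int f\,d\mu_{A_n}=\frac1{2\pi}\int\Delta f(w)\int\log s\,d\nu_{A_n-w}(s)\,d^2w.
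\]
By \eqref{eq:UI}, replacing $\log s$ with $\log\max(s,t)$ causes an $L^1$ error which vanishes as $n\to\infty$ and then $t\to0$. For fixed $t$, the second moment bound lets us pass to the limit in the modified integrals, or in their difference. Finally, the ESMs are tight by Weyl's inequality $\int|w|^2d\mu_{A_n}\le\norm{A_n}_{HS}^2/n$.
\end{proof}

\subsection{Outline of proof}
When $np_n\to c$, put $c_k=c\,\P(\xi_k\ne0)$ for $k=1,2$, and
\[
\bar c=\frac{c_1-c_2}{\log(c_1/c_2)},
\]
read as $c_1$ if $c_1=c_2$. The directed graph of nonzero entries is supercritical exactly when $\bar c>1$. We distinguish two regimes.
\begin{itemize}
\item \emph{Sparse:} $d\to\infty$ and $A_n=d^{-1/2}X_n+D_n$, with $D_n$ as in Theorem \ref{thm:univ}.
\item \emph{Supersparse:} $d\to c$, $\bar c>1$ and $A_n=X_n$.
\end{itemize}

\begin{thm}\label{thm:aux}
For a nondegenerate model, $(A_n)$ is regular in both regimes.
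\end{thm}

Section \ref{sec:sv} treats the singular value measures and Section \ref{sec:UI} proves Theorem \ref{thm:aux}. The framework of Section \ref{sec:UI} is due to Sah, Sahasrabudhe and Sawhney \cite{SSS1,SSS2}: one restores deleted rows and columns, and follows a product of singular values along a random walk. The device of saving vertices of high degree for last is also from \cite{SSS2}; see \cite{FKSS} too. In those papers a row and a column are added in two independent steps. Here they must be added together, and the final step requires a quadratic small ball estimate, which we obtain by the decoupling method of \cite{CTV}.

The walk needs approximate null vectors to be spread out. In the sparse regime, arguments based on unique neighbors are not available, since $D_n$ may have no zero entries. In Section \ref{sec:sparse} we instead remove an exceptional set of indices by a Schur complement. This set does not depend on $z$, so \eqref{eq:monic} controls its determinant. The remaining matrix is handled by counting cells of a hyperplane arrangement. Section \ref{sec:super} treats the supersparse regime by comparison with a branching process.

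\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:univ} and \ref{thm:super}]
Theorem \ref{thm:univ} follows from Theorem \ref{thm:aux}, Proposition \ref{prop:lind} and Lemma \ref{lem:herm}(i).

For Theorem \ref{thm:main}, take $D_n=d^{-1/2}F_n$. As its rank is $o(n)$, it has no effect on limits of singular value measures. By Theorem \ref{thm:aux} and Lemma \ref{lem:herm}(i), we may therefore assume $F_n=0$. Theorem \ref{thm:univ} then lets us replace $X_n$ by the dense nondegenerate model
\[
e^{i(\arg\rho)/2}\Big(\sqrt{(1+|\rho|)/2}\,H_1+i\sqrt{(1-|\rho|)/2}\,H_2\Big),
\]
where $H_1,H_2$ are independent GUE matrices. Its normalized ESM tends to $\mu_\rho$, by the Gaussian case of \cite{NO} if $|\rho|<1$ and by Wigner's theorem if $|\rho|=1$.

Theorem \ref{thm:super} is part of Proposition \ref{prop:local} if $\bar c\le1$. If $\bar c>1$, combine that proposition with Theorem \ref{thm:aux} and Lemma \ref{lem:herm}(ii).
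\end{proof}

\section{Convergence of the empirical singular value measures}\label{sec:sv}

The methods of this section are standard. For $D_n=0$, a comparison of the following kind appears in \cite[Section 3]{CO}.

\begin{prop}\label{prop:lind}
Let $A_n,A_n'$ be the two matrices in Theorem \ref{thm:univ}. For every $w\in\C$, we have $\nu_{A_n-w}-\nu_{A_n'-w}\to0$ weakly in probability.
\end{prop}
\begin{proof}
Absorb $w$ into $D_n$. Fix a nonreal $\omega$ and put
\[
R=\begin{pmatrix}-\omega&A\\A^*&-\omega\end{pmatrix}^{-1},\qquad g(A)=\frac1{2n}\tr R.
\]
This is the Stieltjes transform of the symmetrization of $\nu_A$. By tightness it suffices to show that $g(A_n)-g(A_n')\to0$ in probability. Changing a row and a column changes $g$ by $O(1/n)$. Exposing one index at a time thus gives variance $O(1/n)$, and we need only compare expectations. The diagonal of $X_n$ can be dropped because $|g(A)-g(A')|\le Cn^{-1/2}\norm{A-A'}_{HS}$.

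The derivatives of $g$ of orders one to three in any pair of mirrored entries are uniformly $O(1/n)$. With $\xi=(\xi_1,\xi_2)$, the expected remainder in the second order Taylor expansion in one pair is therefore at most
\[
Cn^{-2}\,\E\big[\norm\xi^2\min(1,\norm\xi/\sqrt d)\big]=o(n^{-2}).
\]
The real $4\times4$ covariance matrix of $d^{-1/2}(X_{ij},X_{ji})$ is $n^{-1}(\Sigma+o(1))$ for a fixed $\Sigma$. Replacing the pairs one at a time by Gaussian pairs of covariance $\Sigma/n$ changes $\E g$ by $o(1)$. We do the same for $A_n'$.

It remains to interpolate between two Gaussian models with the same $\rho$. View $R$ as an $n\times n$ array of $2\times2$ blocks. An increment $(a,b)$ in $(A_{ij},A_{ji})$ has second order term
\[
\frac1{2n}\tr\big[(R^2)_{ii}ER_{jj}E^*+(R^2)_{jj}E^*R_{ii}E+(R^2)_{ji}ER_{ji}E+(R^2)_{ij}E^*R_{ij}E^*\big],
\]
where $E=\left(\begin{smallmatrix}0&a\\\bar b&0\end{smallmatrix}\right)$. By Gaussian integration by parts, the derivative along the interpolation is the expected sum over $i<j$ of the differences between the averages of this expression under the two laws of $(a,b)$. The first two terms involve only $|a|^2,|b|^2,ab,\overline{ab}$, so they cancel. The others contribute at most $Cn^{-2}\norm R_{HS}\norm{R^2}_{HS}=O(1/n)$.
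\end{proof}

For bounded $d$, draw an arrow $j\to i$ if $i\ne j$ and $X_{ij}\ne0$. The function $\phi(t)=(c_1/c_2)^t$ satisfies
\begin{equation}\label{eq:phi}
c_1\int_0^t\phi+c_2\int_t^1\phi=\bar c\,\phi(t),\qquad0\le t\le1.
\end{equation}

\begin{prop}\label{prop:local}
Suppose $d\to c\in(0,\infty)$. For every $w\in\C$, the measure $\nu_{X_n-w}$ converges weakly in probability to a limit depending only on $w$, $c$, $r$ and the law of $(\xi_1,\xi_2)$. If $\bar c\le1$, then $\mu_{X_n}$ converges in the same sense.
\end{prop}
\begin{proof}
The open pairs form an Erd\H os--R\'enyi graph. A ball of fixed radius around a uniform vertex, together with the entries on its edges, converges in total variation to the ball in the following weighted tree. Take a Poisson$(c(2-r))$ Galton--Watson tree, and give its vertices independent uniform labels in $[0,1]$. Put an independent copy of the limit of $\zeta$ on each edge, oriented by the order of the labels. The balls around two independent uniform vertices are asymptotically independent. Hence the average over vertices of any bounded function of such a ball converges in probability to a constant.

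Set to zero the row and column of each vertex having degree greater than $L$, or an entry of modulus greater than $L$. The expected proportion of these vertices tends to zero as $L\to\infty$, uniformly in $n$. The resulting matrix has bounded norm, and the even moments of its shifted singular value measure are averages of the kind just described. The first assertion follows from the moment method and interlacing.

In the tree, the labels of the vertices reachable from the root along arrows form a multitype branching process, whose mean operator is the left side of \eqref{eq:phi}. If $\bar c\le1$, the sum of $\phi$ over a generation is a nonnegative supermartingale. The generation sizes are then almost surely bounded. Each individual is childless with probability at least $e^{-c}$, so the process dies out.

Ordering the strongly connected components makes $X_n$ block triangular. Thus $\mu_{X_n}$ is the average over $j$ of the ESM of the block containing $j$. If at most $L$ vertices are reachable from $j$, this block is determined by the ball of radius $L+1$. The proportion of other vertices vanishes as $n\to\infty$ and then $L\to\infty$, which proves the second assertion.
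\end{proof}

\section{Uniform integrability of the logarithm}\label{sec:UI}

From now on the model is nondegenerate and $B=A_n-z$. All probabilities include the choice of $z$, so every principal submatrix of $B$ is almost surely invertible.

\begin{prop}\label{prop:UI}
In either regime, for every $\eps>0$ there is $\theta>0$ such that
\[
\limsup_{n\to\infty}\P\big(\Lambda_{\lfloor\theta n\rfloor}(B)>\eps n\big)\le\eps.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:aux}]
Let $k=\lfloor\theta n\rfloor$. If $\Lambda_k(B)\le\eps n$, then $\sigma_{n-k}(B)\ge e^{-2\eps/\theta}$, so the integral in \eqref{eq:UI} is at most $\eps$ for $t\le e^{-2\eps/\theta}$. The complementary event contributes $O(\sqrt\eps)$, because $\Lambda_n(B)/n$ is bounded in $L^2$.
\end{proof}

We deduce Proposition \ref{prop:UI} from lower bounds on $|\det B|$, using the following observation.

\begin{lem}\label{lem:compare}
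Let $M$ be $m\times m$, where $0<n-2k\le m-h\le n$. Suppose that $\sigma_i(M)\ge\sigma_{i+k}(B)$ for $i\le n-2k$. Then
\[
\Lambda_k(B)\le\log\frac{\Pi_h(M)}{|\det B|}+2k\log^-\sigma_{m-h}(M)+\sqrt{2k}\,\norm B_{HS}.
\]
\end{lem}
\begin{proof}
We have $\Pi_h(M)\ge\min(1,\sigma_{m-h}(M))^{2k}\prod_{k<i\le n-k}\sigma_i(B)$. Divide by $|\det B|$ and apply the second bound of \eqref{eq:monic} to the $2k$ singular values of $B$ that remain.
\end{proof}

\subsection{Adding a row and a column together}

We first state the small ball estimates, which are proved in Appendix \ref{app}. A \emph{$K$-star} on a finite set $R$ is a random pair $(x,y)\in\C^R\times\C^R$ formed as follows. Choose a uniform $K$-subset $N$ of $R$, let $(y_i,x_i)$, $i\in N$, be independent copies of $\zeta$, and set all other coordinates to zero.

\begin{lem}\label{lem:LO}
Let $(x,y)$ be a $K$-star on $R$, and let $0<q\le1$.
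\begin{enumerate}[label=(\roman*)]
\item Let $a_i$, $i\in R$, be vectors of which at least $q|R|$ have norm at least $1$. For any vector $w$, possibly depending on $N$,
\[
\P\Big(\Big\|w+\sum_ix_ia_i\Big\|<\kappa/2\Big)\le C(qK)^{-1/2}.
\]
The same holds for $y$.
\item Suppose at least $q|R|^2$ off-diagonal entries of a matrix $G$ have modulus at least $1$. For any complex affine function $f$,
\[
\P\big(|x^\T Gy+f(x,y)|<\kappa^2/8\big)\le C(qK)^{-1/4}.
\]
\end{enumerate}
\end{lem}

Given parameters $\delta\in(0,1)$ and $\Gamma\ge1$, put
\[
\ell(h)=\Gamma\log^9(en/h),\qquad\beta_h=\tfrac14\sqrt{h/n}\,e^{-\ell(\lceil h/2\rceil)}.
\]

\begin{defn}
A square matrix $M$ of dimension at most $n$ is \textbf{$h$-spread} if the following holds, and also holds with $M^\T$ in place of $M$. For every set $S$ with $|S|\le\delta n$, every $h$-dimensional subspace contains a unit vector $v$ with $\norm{Mv}+\norm{v_{S^c}}\ge e^{-\ell(h)}$.
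\end{defn}

\begin{lem}\label{lem:lev}
Let $M$ be $\lceil h/2\rceil$-spread, and let $P$ be an orthogonal projection of rank $h$ with $\norm{MP}\le\beta_h$ or $\norm{PM}\le\beta_h$. Then $\norm{Pe_i}\ge\beta_h$ for more than $\delta n$ indices $i$.
\end{lem}
\begin{proof}
By transposition we may assume $\norm{MP}\le\beta_h$. Let $S$ be the set of indices in question. On the range of $P$, the map $v\mapsto v_{S^c}$ has squared Hilbert--Schmidt norm at most $n\beta_h^2$. It thus has norm at most $\beta_h\sqrt{2n/h}$ on some subspace of dimension $\lceil h/2\rceil$. Unit vectors in that subspace satisfy $\norm{Mv}+\norm{v_{S^c}}<e^{-\ell(\lceil h/2\rceil)}$. Hence $|S|>\delta n$.
\end{proof}

\begin{lem}\label{lem:border}
Let $M$ be $m\times m$ and $M^+=\left(\begin{smallmatrix}M&y\\x^\T&a\end{smallmatrix}\right)$. Then $\Pi_{h+1}(M^+)\ge\Pi_h(M)$ for $h\ge0$. For $h\ge2$, let $P$ and $P'$ project on the last $h-1$ right and left singular vectors of $M$, respectively. Then
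\[
\Pi_{h-1}(M^+)\ge\tfrac12\norm{x^\T P}\,\norm{P'y}\,\Pi_h(M).
\]
If $G=M^{-1}$ exists and $Q=a-x^\T Gy$, then
\begin{equation}\label{eq:last}
|\det M^+|=\Pi_1(M)\,|Q|/\norm G.
\end{equation}
\end{lem}
\begin{proof}
The first claim is interlacing, and \eqref{eq:last} is Schur's formula. For the second claim, change bases so that $M=\Sigma_1\oplus\Sigma_2$ is diagonal with decreasing entries, where $\Sigma_2$ is $h\times h$. We may assume that $\det\Sigma_1=\Pi_h(M)>0$. Let $x',y'$ consist of the last $h$ coordinates of $x,y$. The Schur complement of $\Sigma_1$ in $M^+$ has the form $\left(\begin{smallmatrix}\Sigma_2&y'\\x'^\T&a'\end{smallmatrix}\right)$.

Compress the $h$ rows of $M^+$ meeting $\Sigma_2$ to one unit direction, and do the same for the $h$ columns. This gives a square matrix of dimension $m-h+2$, whose determinant has modulus at most $\Pi_{h-1}(M^+)$. Optimizing over the two directions,
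\[
\Pi_{h-1}(M^+)\ge\omega\,\Pi_h(M),\qquad\text{where }\omega:=\norm{a'\Sigma_2-y'x'^\T}.
\]
Since $y'x'^\T$ has rank at most one, $|a'|\sigma_2(\Sigma_2)\le\omega$. Deleting the first row and column of $a'\Sigma_2-y'x'^\T$ now gives $\norm{x^\T P}\norm{P'y}\le\omega+|a'|\sigma_2(\Sigma_2)\le2\omega$.
\end{proof}

\begin{lem}[The walk]\label{lem:walk}
Let $u\le n/4$ and $2\le h\le u/2$ be even. Let $M_u,\dots,M_1$ be random square matrices with dimensions in $[n/2,n]$, adapted to $\sigma$-algebras $\mathcal F_u\subseteq\dots\subseteq\mathcal F_1$. Suppose that $M_{k-1}$ is obtained by bordering $M_k$ with vectors $x^{(k)},y^{(k)}$ as in Lemma \ref{lem:border}. Assume that, for all $\mathcal F_k$-measurable vectors $a_i$ of which at least $\delta n$ have norm at least $1$,
\[
\P\Big(\Big\|\sum_ix^{(k)}_ia_i\Big\|<e^{-\Gamma}\,\Big|\,\mathcal F_k\Big)\le\eps_0,
\]
and likewise for $y^{(k)}$. Then, outside an event of probability $C\eps_0^{1/4}$, the following holds. If $M_k$ is $g$-spread for all $k$ and all $k/6\le g\le u$, then
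\[
\log\Pi_1(M_1)\ge\log\Pi_h(M_u)-C\Gamma u\log^9(en/u).
\]
\end{lem}
\begin{proof}
Start with $h_u=h$ and proceed through $k=u,\dots,2$. If $h_k>k/2$ and
\begin{equation}\label{eq:success}
\Pi_{h_k-1}(M_{k-1})\ge\tfrac12e^{-2\Gamma}\beta_{h_k-1}^2\,\Pi_{h_k}(M_k),
\end{equation}
set $h_{k-1}=h_k-1$. Otherwise set $h_{k-1}=h_k+1$. Then $1\le h_k\le3u/2$ and $h_k\equiv k\pmod 2$. An upward step does not decrease $\log\Pi_{h_k}(M_k)$, and a downward step decreases it by at most $C\Gamma\log^9(en/k)$. It is therefore enough to show that $h_1=1$.

Call $k\ge2$ a \emph{failure} if $h_k>k/2$, the matrix $M_k$ is $\lfloor h_k/2\rfloor$-spread, and \eqref{eq:success} is false. Suppose the first two conditions hold, and let $m$ be the dimension of $M_k$. If $\sigma_{m-h_k+2}(M_k)>\beta_{h_k-1}$, then \eqref{eq:success} follows from $\Pi_{h_k-1}(M_{k-1})\ge\Pi_{h_k-2}(M_k)$. If not, Lemma \ref{lem:lev} applies to both projections in Lemma \ref{lem:border}. In either case a failure has conditional probability at most $2\eps_0$. This is a union bound, so $x^{(k)}$ and $y^{(k)}$ need not be independent.

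Assume the spreading hypothesis of the lemma. It covers $g=\lfloor h_k/2\rfloor$ whenever $h_k>k/2$ and $k\ge2$. Let $k\geq 2$ be the smallest index with $h_k\le k/2$, and let $f$ count the failures among $k-1,\dots,2$. Then
\[
h_1\le(k/2+1)-(k-2)+2f.
\]
If $h_1\ne1$, then $h_1\ge3$ by parity, so $f\ge k/4$. The probability that this occurs for some $k$ is at most $\sum_{k\ge1}2^k(2\eps_0)^{k/4}$, which is $O(\eps_0^{1/4})$ for small $\eps_0$.
\end{proof}

\subsection{A bound on the intermediate singular values}

\begin{lem}\label{lem:inter}
In the sparse regime, let $M$ be the leading $m\times m$ block of $B$, where $m\ge n/2$. With high probability, $\sigma_{m-k}(M)\ge c'k/n$ for all $10nd^{-1/4}\le k\le m/2$.
\end{lem}
\begin{proof}
Condition on $z$, fix $nd^{-1/4}\le k\le m/6$, and delete the last $k$ rows of $M$. Let $x^\T$ be a remaining row, with index $i$. Let $P$ project on the vectors that vanish at $i$ and are annihilated by all the other remaining rows. Then $P$ has rank at least $k$ and is independent of $x$. The distance from $x^\T$ to the span of the other remaining rows is at least $\norm{x^\T P}$.

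Condition on $P$ and put $a=x-x'$, where $x'$ is an independent copy. By \eqref{eq:Omega}, the set $I=\{j:\kappa\le\sqrt d\,|a_j|\le2/\kappa\}$ contains each $j\ne i$ independently with probability at least $\kappa^2p_n$. By Chebyshev's inequality,
\[
\Sigma:=\sum_{j\in I}|a_j|^2P_{jj}\ge c'k/n
\]
except with probability $Cn/(dk)$. Now multiply the $a_j$, $j\in I$, by independent random signs, which preserves the law of $a$. With respect to these signs, $\norm{a^\T P}^2$ has mean $\Sigma'\ge\Sigma$. Its variance is at most $C\Sigma'/d$, because $\sum_l|P_{jl}|^2=P_{jj}$. Chebyshev's inequality and the bound $\P(\norm{x^\T P}\le t)^2\le\P(\norm{a^\T P}\le2t)$ give
\[
\P(\norm{x^\T P}^2\le c'k/n)\le C\sqrt{n/(dk)}.
\]
Outside an event of probability $C(n/k)^{3/2}d^{-1/2}$, at most $k$ rows are this close to the span of the others. Delete them too. For a matrix with independent rows, $\sum\sigma_i^{-2}$ equals the sum of the inverse squared distances from each row to the span of the others \cite[Lemma A.4]{TV}. Here this sum is at most $Cn^2/k$. It follows that $M$ has at most $3k$ singular values below $c'k/n$. A union bound over dyadic $k$ costs $O(d^{-1/8})$ and finishes the proof.
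\end{proof}

\subsection{The sparse regime}
Put $u=4\lfloor nd^{-1/5}\rfloor$, $V=[n-u-\lceil2n/d\rceil]$ and $V_0=[n]\setminus V$. The next result is proved in Section \ref{sec:sparse}.

\begin{prop}\label{prop:sparse}
In the sparse regime there are a constant $\delta_0>0$, a $\sigma$-algebra $\mathcal H\subseteq\sigma(X_n)$, and $\mathcal H$-measurable sets $W\subseteq Z\subseteq[n]$ with the following properties on an event in $\mathcal H$ of probability $1-o(1)$.
\begin{enumerate}[label=(\roman*)]
\item We have $|W|\le2n/d$ and $|Z|\le14n/d$. The rows and columns of $X_n$ indexed by $W$ are determined by $\mathcal H$.
\item Let $j\in V_0\setminus W$. Given $\mathcal H$ and all other entries, $(X_{ij},X_{ji})_{i\in V\setminus Z}$ has its original law conditioned on an event of probability at least $1/2$.
\item Let $T=[n]\setminus W$ and $\widehat B=B_{TT}-B_{TW}B_{WW}^{-1}B_{WT}$. With high probability, for all $1\le s\le\delta_0n$, all $U\subseteq T$ with $|U|\le6s$, and all $v\in\C^T$,
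\begin{equation}\label{eq:double}
v_s^*\le d\,e^{C\log^2(en/s)}\big(v_{2s}^*+n^{-1/2}\norm{(\widehat Bv)_{T\setminus U}}\big).
\end{equation}
The same is true for $\widehat B^\T$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:UI} in the sparse regime]
Iterate \eqref{eq:double} over $s=g,2g,4g,\dots$. For $g\le\delta_0n$ and $|U|\le6g$, this gives
\begin{equation}\label{eq:iterate}
v_g^*\le e^{C\log d\,\log^3(en/g)}\big(v^*_{\lceil\delta_0n\rceil}+n^{-1/2}\norm{(\widehat Bv)_{T\setminus U}}\big).
\end{equation}
Every $g$-dimensional subspace $H$ contains a unit vector with $v_g^*\ge n^{-1/2}$. Indeed, an extreme point of $\{v\in H:\norm v_\infty\le1\}$ has at least $g$ coordinates of modulus one. For $k\le u$, let $M_k$ be $\widehat B$ with its last $k$ indices deleted; these indices lie in $V_0$. By \eqref{eq:iterate}, $M_k$ is $g$-spread for $k/6\le g\le u$, with $\delta=\delta_0/2$ and $\Gamma=C\log d$.

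\emph{Step 1: the walk.} Let $R=V\setminus Z$, so that $|R|=n-o(n)$. Let $\mathcal F_k$ reveal $\mathcal H$, $z$, and all entries except those between $R$ and the last $k$ indices of $T$. The vectors bordering $M_k$ are $\mathcal F_k$-measurable vectors plus $d^{-1/2}$ times the entries in Proposition \ref{prop:sparse}(ii). Removing the conditioning in (ii) costs a factor of two in probability. Given the number $K$ of open pairs, those entries then form a $K$-star on $R$, and $K\ge d/2$ with probability $1-O(1/d)$. By Lemma \ref{lem:LO}(i), Lemma \ref{lem:walk} applies with $\eps_0=O(d^{-1/2})$. Since $u\log^{10}d=o(n)$, with high probability
\[
\Pi_1(M_1)\ge e^{-o(n)}\Pi_{u/2}(M_u).
\]

\emph{Step 2: the last index.} Let $G=M_1^{-1}$, and let $G_{\max}\ge\norm G/n$ be the largest modulus of its entries. If $v$ is a column of $G$ extended by zero, then $\widehat Bv$ has at most two nonzero coordinates. By \eqref{eq:iterate} with $g=1$, at least $\delta_0n$ coordinates of $v$ have modulus at least $\gamma\norm v_\infty$, where $\gamma=e^{-C\log^4n}$. The same holds for rows. Apply this to a row containing a largest entry, and then to the columns through the large entries of that row. We find at least $\delta_0^2n^2/4$ off-diagonal entries in $R\times R$ of modulus at least $\gamma^2G_{\max}$. This conclusion concerns only $M_1$, so Lemma \ref{lem:LO}(ii) can be applied given $\mathcal F_1$. With high probability it yields $|Q|\ge\kappa^2\gamma^2G_{\max}/(8d)$ in \eqref{eq:last}, and so $|\det\widehat B|\ge e^{-o(n)}\Pi_1(M_1)$.

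\emph{Step 3: conclusion.} As $W$ does not depend on $z$, \eqref{eq:monic} shows that $|\det B_{WW}|\ge e^{-o(n)}$ with high probability. Therefore $|\det B|\ge e^{-o(n)}\Pi_{u/2}(M_u)$.

The matrix $M_u$ arises from $B_{VV}$ by adding or deleting $O(n/d)$ indices and making a perturbation of rank at most $|W|$. By Lemma \ref{lem:inter}, it has at most $u/4+O(n/d)\le u/2$ singular values below $c'u/n$. Interlacing also gives $\sigma_i(M_u)\ge\sigma_{i+3u}(B)$. Lemma \ref{lem:compare} with $k=3u$ and $h=u/2$ now yields $\Lambda_{3u}(B)=o(n)$ with high probability. Applying Lemma \ref{lem:inter} to $B$, we obtain with high probability
\[
\Lambda_{\lfloor\theta n\rfloor}(B)\le o(n)+\sum_{k\le\theta n}\log^+\frac n{c'k}\le o(n)+Cn\theta\log(e/\theta).\qedhere
\]
\end{proof}

\subsection{The supersparse regime}
Here we need the following result, proved in Section \ref{sec:super}.

\begin{prop}\label{prop:super}
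In the supersparse regime, for every $\eps>0$ there are constants $\delta,\Gamma$ such that, with probability at least $1-\eps-o(1)$, every principal submatrix of $B$ whose index set contains $V:=[n-\lfloor\delta n/2\rfloor]$ is $h$-spread for all $h$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:UI} in the supersparse regime]
It suffices to prove the proposition with $\eps$ replaced by a fixed multiple. Take $\delta,\Gamma,V$ from Proposition \ref{prop:super}, with $e^{-\Gamma}\le\kappa/2$, and put $V_0=[n]\setminus V$. Outside an event of probability $2\eps+o(1)$, its conclusion holds and $\norm B_{HS}\le C_\eps\sqrt n$. We choose a large integer $J$, then a large integer $K_1$, and then a small $\theta_0>0$.

\emph{Step 1: choosing a degree.} Put $\beta=\beta_1=e^{-O(\log^9n)}$ and $\gamma=\beta^3/n^2$. For $j\in V_0$, let $G$ be the inverse of $B$ with index $j$ deleted, and let $G_{\max}$ be the largest modulus of its entries. Define $q_j$ so that $q_j|V|^2$ off-diagonal entries in $V\times V$ have modulus at least $\gamma G_{\max}$. The law of $q_j$ does not depend on $j$. If $K_{i+1}=K_i^4$, the intervals $(K_i^{-2},K_i^{-1/2})$ are disjoint. For each $n$ we can therefore fix $K\in\{K_1,\dots,K_J\}$ with
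\[
\P(K^{-2}<q_j<K^{-1/2})\le1/J.
\]
Let $\mathcal A$ consist of the $j\in V_0$ lying in exactly $K$ open pairs, all of which join $j$ to $V$. Its size has mean of order $n$ and variance $O(n)$. For small $\theta_0$ we thus have $|\mathcal A|\ge\frac12\E|\mathcal A|\ge\theta_0n$ with high probability. List $\mathcal A$ in uniformly random order as $j_1,j_2,\dots$. The event $j\in\mathcal A$ is independent of $q_j$, so
\begin{equation}\label{eq:gap}
\P(K^{-2}<q_{j_1}<K^{-1/2})\le\frac2{\E|\mathcal A|}\sum_{j\in V_0}\frac{\P(j\in\mathcal A)}J+o(1)=\frac2J+o(1).
\end{equation}
Let $M_k$ be $B$ with $j_1,\dots,j_k$ deleted. Given $z$, the ordered set $\mathcal A$, and $M_k$, the vectors that restore $j_k$ form a $K$-star on $V$.

\emph{Step 2: the last index.} We claim that, after discarding a further event of probability at most $\eps$,
\begin{equation}\label{eq:laststep}
|\det B|\ge e^{-o(n)}\Pi_1(M_1).
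\end{equation}
Let $G=M_1^{-1}$ and $q=q_{j_1}$. By \eqref{eq:last}, we need $|Q|\ge e^{-o(n)}G_{\max}$. If $q\ge K^{-1/2}$, Lemma \ref{lem:LO}(ii) gives this except with probability $CK^{-1/8}$. By \eqref{eq:gap}, it remains to consider $q\le K^{-2}$.

In this case $G_{\max}<\beta^{-2}$. Otherwise Lemma \ref{lem:lev} with $h=1$ applies to a row of $G$ containing a largest entry, and gives $\delta n$ entries of modulus at least $\beta G_{\max}$. It then applies to each corresponding column, and gives $\delta n$ entries of modulus at least $\beta^2G_{\max}$. This forces $q\ge\delta^2/5>K^{-2}$.

It now suffices to show that $|Q|>\beta$. Suppose not. The vector $v=(-Gy,1)$ has norm at least one and satisfies $\norm{Bv}=|Q|\le\beta$. By Lemma \ref{lem:lev}, $|(Gy)_i|\ge\beta$ for at least $\delta n/2$ indices $i\in V$. Let $N$ be the $K$-set underlying the star. Since $\norm y_1\le n^2$, each such $i$ has some $i'\in N$ with $|G_{ii'}|\ge\beta/n^2\ge\gamma G_{\max}$. Thus $V\times N$ contains at least $\delta n/2-K$ of the entries counted by $q$. Given $M_1$, the expected number of these is $qK|V|\le n/K$. The event in question has probability $O(1/(\delta K))$, and \eqref{eq:laststep} follows.

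\emph{Step 3: choosing a starting time.} For $0\le i\le J$, set
\[
u_i=2^{J+4-i}\lfloor\theta_0n/2^{J+4}\rfloor,\qquad h_i=u_i/4,\qquad f_i=\log\Pi_2(M_{u_i}).
\]
Let $\mathcal L=C\Gamma n\theta_0\log^9(e/\theta_0)$. For each $i<J$, apply Lemma \ref{lem:walk} from $M_{u_i}$ to $M_1$, and also from $M_{u_i}$ to $M_{u_{i+1}+1}$. Lemma \ref{lem:LO}(i) supplies its hypothesis with $\eps_0=C(\delta K)^{-1/2}$. Outside an event of probability $CJ(\delta K)^{-1/8}\le\eps$, we get
\begin{equation}\label{eq:scales}
\min\big(\log\Pi_1(M_1),\,f_{i+1}\big)\ge\log\Pi_{h_i}(M_{u_i})-\mathcal L\qquad(0\le i<J),
\end{equation}
where we used $\Pi_2(M_{u_{i+1}})\ge\Pi_1(M_{u_{i+1}+1})$.

Write $s_i=\sigma_{n-u_i-h_i}(M_{u_i})$. By \eqref{eq:scales},
\[
f_{i+1}-f_i\ge(h_i-2)\log(1/s_i)-\mathcal L.
\]
The deleted indices do not depend on $z$. By \eqref{eq:monic} we therefore have $f_J-f_0\le C'_\eps n$ outside an event of probability $\eps$, where $C_\eps'$ does not depend on $J,K,\theta_0$. Hence some $i<J$ satisfies
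\[
u_i\log^-s_i\le8(C'_\eps n/J+\mathcal L).
\]
Apply Lemma \ref{lem:compare} to $M_{u_i}$ with $k=2u_i$ and $h=h_i$. Together with \eqref{eq:laststep} and \eqref{eq:scales}, it gives
\[
\Lambda_{2u_J}(B)\le\Lambda_{2u_i}(B)\le33\mathcal L+32C'_\eps n/J+2C_\eps\sqrt{\theta_0}\,n+o(n).
\]
This is at most $\eps n$ by the choice of $J$ and $\theta_0$. We may take $\theta=2^{-J}\theta_0$.
\end{proof}

\section{Proof of Proposition \ref{prop:sparse}}\label{sec:sparse}

Write $A=A_n$. The idea is that $B\C^W$ lies in $\C^W+A\C^W$, which does not depend on $z$. Along with $W$ and $Z$, we construct a linear map that annihilates this space and fixes each $e_i$ with $i\notin Z$.

\subsection{The setup}
We use a known fact about selecting rows (see \cite{AB}), and include its proof.

\begin{lem}\label{lem:select}
Let $H\subseteq\C^n$ have dimension $k\le n/2$. There is an $n\times n$ matrix $E$ of rank $k$, with at most $2k$ nonzero columns, such that $\norm E_{HS}^2\le n$ and $Ey=y$ for all $y\in H$.
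\end{lem}
\begin{proof}
Assume $k\ge1$. Let the columns of $Y$ be an orthonormal basis of $H$, and let $Y_J$ consist of the rows indexed by $J$. Summing over $|J|=2k$, the Cauchy--Binet formula gives
\[
\sum_J\det(Y_J^*Y_J)=\binom{n-k}k,\qquad\sum_J\tr\operatorname{adj}(Y_J^*Y_J)=k\binom{n-k+1}{k+1}.
\]
The second sum is at most $n$ times the first. So for some $J$ the matrix $Y_J^*Y_J$ is invertible, and its inverse has trace at most $n$. Put $Ey=Y(Y_J^*Y_J)^{-1}Y_J^*y_J$.
\end{proof}

Split $V$ into three intervals $V_1,V_2,V_3$, each of size at least $n/4$. Set $O_j=V_2,V_3,V_1,V$ for $j\in V_1,V_2,V_3,V_0$, respectively. We say that $j$ \emph{owns} the pairs $\{i,j\}$ with $i\in O_j$. No pair has two owners, and for fixed $j$ the variables $(X_{ij},X_{ji})$, $i\in O_j$, are i.i.d.

Call $j$ \emph{$Z$-rich} if, among the entries $X_{ij}$ with $i\in O_j\setminus Z$, at least $160$ lie in $\Omega_1$ and at least $\kappa n/10$ lie in $\Omega_0$, and the same is true of the entries $X_{ji}$. Each of these four conditions counts successes in trials with some success probability $\pi\ge\kappa p_n$. If $|Z|\le n/20$, Chernoff's bound shows that the condition fails with probability at most $e^{-n\pi/40}$. For fixed sets $Z\subseteq Z'$ of size at most $n/20$, we obtain
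\begin{equation}\label{eq:rich}
\begin{gathered}
\P(j\text{ is not $Z$-rich})\le e^{-c'd},\\
\P(j\text{ is not $Z'$-rich}\mid j\text{ is $Z$-rich})\le e^{-c'd}|Z'\setminus Z|/n.
\end{gathered}
\end{equation}
For the second bound, a condition that holds for $Z$ and fails for $Z'$ requires both a success in $Z'\setminus Z$ and too few successes outside $Z'$. These events are independent, so their intersection has probability at most $|Z'\setminus Z|\,\pi e^{-n\pi/40}$.

\subsection{Construction of the exceptional sets}
Begin with $W_0=Z_0=P_{-1}=\varnothing$ and $\Phi_{-1}=I$. Round $t\ge0$ has three parts.
\begin{enumerate}
\item Reveal the diagonal, the pairs without an owner, the pairs meeting $W_t$, and the pairs $\{i,j\}$ with $i\in O_j\cap Z_t$. Reveal also the set $P_t$ of indices outside $W_t$ that are not $Z_t$-rich. If $|P_t|>2^{-t}n/d$, abort, and define the later sets $P_{t'}$ to be empty.
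\item Apply Lemma \ref{lem:select} to
\[
\Phi_{t-1}\operatorname{span}\{e_j,\,Ae_j,\,A^\T e_j:j\in P_{t-1}\},
\]
which is known because $P_{t-1}\subseteq W_t$. Call the resulting matrix $E_t$, and let $J_t$ index its nonzero columns. Then $|J_t|\le6|P_{t-1}|$.
\item Put $\Phi_t=(I-E_t)\Phi_{t-1}$, $W_{t+1}=W_t\cup P_t$ and $Z_{t+1}=Z_t\cup P_t\cup J_t$.
\end{enumerate}

Given everything revealed through round $t$, the families
\begin{equation}\label{eq:free}
(X_{ij},X_{ji})_{i\in O_j\setminus Z_t},\qquad j\notin W_{t+1},
\end{equation}
are independent, and each has its original law conditioned on $j$ being $Z_t$-rich. This follows by induction. The sets $W_{t+1}\subseteq Z_{t+1}$ are known after round $t$. About a family in \eqref{eq:free}, the next round reveals only its members indexed by $Z_{t+1}$ and whether $j$ is $Z_{t+1}$-rich. If it is, then the earlier conditioning is redundant.

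Let $a_t=\E|P_t|$. By \eqref{eq:rich},
\[
a_0\le e^{-c'd}n,\qquad a_{t+1}\le e^{-c'd}(a_t+6a_{t-1}).
\]
Hence $a_t\le4^{-t}e^{-c'd}n$, and the probability of aborting is at most $2de^{-c'd}=o(1)$. If we do not abort, nothing changes after round $\lceil\log_2n\rceil+2$. Let $W,Z,\Phi$ be the final values, and let $\mathcal H$ be generated by everything revealed. Parts (i) and (ii) of the proposition follow from the bounds on $|P_t|$ and the description of \eqref{eq:free}. By construction,
\begin{equation}\label{eq:Phi}
\Phi B\C^W=\Phi B^\T\C^W=0,\qquad\Phi e_i=e_i\quad(i\notin Z).
\end{equation}

For each $1\le s\le n$ there is an $\mathcal H$-measurable decomposition
\begin{equation}\label{eq:split}
\Phi=\Phi'+\Phi'',\qquad\norm{\Phi'}\le e^{C\log^2(en/s)},\qquad\rank\Phi''\le2s.
\end{equation}
To see this, let $\tau=\lceil\log_2(2n/s)\rceil$. The ranks of the $E_t$ with $t>\tau$ sum to at most $s$, and we discard these factors. From each of $E_1,\dots,E_\tau$, remove its $\lfloor s/\tau\rfloor$ largest singular values, leaving a matrix of norm at most $\sqrt{n\tau/s}$. The modified product $\Phi'$ differs from $\Phi$ by rank at most $2s$, and has norm at most $(1+\sqrt{n\tau/s})^\tau$.

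\subsection{Proof of part (iii)}
Condition on $\mathcal H$ and $z$. We treat $B$; the construction is symmetric in rows and columns, so the same proof works for $B^\T$. We may restrict to the event
\begin{equation}\label{eq:HS}
\norm{D_n-z}_{HS}+d^{-1/2}\norm{X_n}_{HS}\le\sqrt{dn},
\end{equation}
which holds with high probability. Fix $s$ and subsets $S_1\subseteq S$ and $U$ of $T$ with $|S_1|=s$, $|S|=2s$ and $|U|\le6s$. There are at most $(Cn/s)^{8s}$ choices. We bound the probability that \eqref{eq:HS} holds and \eqref{eq:double} fails for a vector whose $s$ largest coordinates lie in $S_1$ and whose $2s$ largest lie in $S$.

\emph{Step 1: a switching.} For each $j\in S_1$, choose uniformly an ordered list of $160$ distinct \emph{old} positions $i\in O_j\setminus Z$ with $X_{ij}\in\Omega_1$. Similarly choose $160$ \emph{new} positions $i'\in O_j\setminus Z$ with $X_{i'j}\in\Omega_0$. Exchange $(X_{ij},X_{ji})$ with $(X_{i'j},X_{ji'})$ for corresponding members of the two lists. This is a symmetric Markov kernel on the rearrangements of each family \eqref{eq:free}. The families are exchangeable, so the switched matrix $\widetilde B$ has the same conditional law as $B$. The event \eqref{eq:HS} is unaffected. It therefore suffices to bound the failure probability for $\widetilde B$.

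Write $\widetilde B=B+Y+Y'$. Here $Y$ records the changes made in the owners' columns, and $Y'$ those made in their rows. Thus $Y'$ has range in $\C^{S_1}$. The matrix $Y$ has at most $320s$ nonzero rows, all outside $Z$, and its nonzero entries have modulus at least $\kappa/\sqrt d$.

Let $H_0$ be spanned by the first $s$ left singular vectors of $B$, and put
\[
H=\Phi\big(B\C^S+\C^{S_1}+\C^U+H_0\big)+\operatorname{range}\Phi''.
\]
This space has dimension at most $12s$ and is determined before the switching.

\emph{Step 2: counting patterns.} Put $t=\kappa/(4\sqrt d)$. We claim that, except with probability $(Cs/n)^{16s}$,
\begin{equation}\label{eq:claim}
(Yv+y)_s^*\ge t\min_{j\in S_1}|v_j|\qquad\text{for all }v\in\C^T\text{ and }y\in H.
\end{equation}
By homogeneity we may take the minimum to be $1$. Condition on $B$ and on the old positions. To $y\in H$ associate the set
\[
I(y)=\{i:\max(|\operatorname{Re}y_i|,|\operatorname{Im}y_i|)>t\}.
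\]
It is determined by which of $4n$ affine functions on a real space of dimension at most $24s$ are positive at $y$. By the usual count of cells in a hyperplane arrangement, at most $\sum_{k\le24s}\binom{4n}k\le(Cn/s)^{24s}$ sets occur.

If $|I(y)|\ge321s$, then $Yv$ vanishes on at least $s$ elements of $I(y)$, and \eqref{eq:claim} holds. Now fix one of the sets $I$ with $|I|<321s$, and expose the $160s$ new positions in turn. Call a new position \emph{wasted} if it lies in $I$, or equals an old position, or equals an earlier new position. By richness, this has conditional probability at most $Cs/n$ at each exposure. So more than $40s$ positions are wasted with probability at most $2^{160s}(Cs/n)^{40s}$. Otherwise, at least $80s$ rows outside $I$ contain exactly one nonzero entry of $Y$. In such a row $i$, every $y$ with $I(y)=I$ satisfies
\[
|(Yv+y)_i|\ge4t-\sqrt2\,t\ge t.
\]
A union bound over $I$ proves the claim.

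\emph{Step 3: conclusion.} Let $v$ have its largest coordinates in $S_1$ and $S$ as above. Apply to $v$ the Schur complement of $\widetilde B$, and let $f$ be the restriction of the result to $T\setminus U$. The vector $\widetilde Bv-f$ lies in $B\C^W+\C^U$. Hence \eqref{eq:Phi} gives $\Phi\widetilde Bv\in\Phi f+H$.

On the other hand, $Bv_{S^c}\in b+H_0$ for some $b$ with
\[
\norm b\le\sigma_{s+1}(B)\norm{v_{S^c}}\le\sqrt{dn/s}\,\sqrt n\,v_{2s}^*.
\]
Since $\Phi Y=Y$, we have $\Phi\widetilde Bv\in Yv+\Phi b+H$. Comparing the two expressions, $Yv+y=\Phi'(f-b)$ for some $y\in H$. Now \eqref{eq:claim} gives
\[
\sqrt s\,t\,v_s^*\le\norm{\Phi'}(\norm f+\norm b),
\]
which implies \eqref{eq:double} by \eqref{eq:split}. The total failure probability is at most $\sum_{s\le\delta_0n}(Cs/n)^{8s}$, and this is $o(1)$ if $\delta_0$ is small. \qed

\section{Proof of Proposition \ref{prop:super}}\label{sec:super}

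Transposing $X_n$ exchanges $c_1$ and $c_2$ and preserves $\bar c$, so it suffices to verify the definition of spreading without transposes. Put $L(s)=\lceil\log^2(n/s)\rceil$. We derive the proposition from the next lemma.

\begin{lem}\label{lem:peel}
Given $\eps>0$, the following holds with probability at least $1-\eps-o(1)$ if $\delta$ is small. Every set $S$ of size $1\le s\le\delta n$ has a subset $S^\circ$ of size at least $s/(2L(s))$ such that
\[
\norm{v_{S^\circ}}\le e^{L(s)^3}\norm{(Bv)_{S\cup V}}\qquad\text{for all }v\in\C^S.
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:super}]
Assume the conclusion of Lemma \ref{lem:peel} and that $\norm B_{HS}\le C_\eps\sqrt n$, allowing probability $\eps/2$ for each to fail. Let $M$ be one of the principal submatrices, let $H$ have dimension $h$, and let $|S|\le\delta n$. Define $S_0=S$ and $S_{t+1}=S_t\setminus S_t^\circ$, stopping at the first $\tau$ with $|S_\tau|<h/2$. If $\tau=0$, a unit vector in $H$ vanishes on $S$ and we are done. Otherwise, with $L=L(h/2)$,
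\[
\tau\le2L\log(2n/h)+1\le C\log^3(en/h).
\]

Choose a unit vector $v\in H$ that vanishes on $S_\tau$ and such that, for every $t<\tau$, the vector $v_{S_t^c}$ is orthogonal to the first $\lfloor h/(2\tau)\rfloor$ right singular vectors of $M$. This is possible because we impose fewer than $h$ linear conditions. Put $a_t=\norm{v_{S_t^c}}$ and $\sigma=C_\eps\sqrt{2n\tau/h}$. Then $\norm{Mv_{S_t^c}}\le\sigma a_t$. Applying Lemma \ref{lem:peel} to $v_{S_t}$ gives
\[
a_{t+1}\le a_t+e^{L^3}(\norm{Mv}+\sigma a_t).
\]
As $a_\tau=1$, we conclude that
\[
\norm{Mv}+a_0\ge\big(1+e^{L^3}(1+\sigma)\big)^{-\tau}\ge e^{-\Gamma\log^9(en/h)}
\]
for a constant $\Gamma$ depending on $\eps$.
\end{proof}

\subsection{The structure of small sets}
Recall that $j\to i$ means $X_{ij}\ne0$. A \emph{source} of $S$ is a strongly connected component of the digraph induced on $S$ that receives no arrow from the rest of $S$. Given $b>0$, call an arrow $j\to i$ \emph{strong} if $i\in V$ and $|X_{ij}|\ge b$. A \emph{private row} of $j\in S$ is an index $i\notin S$ that receives a strong arrow from $j$ and no other arrow from $S$. Private rows are the unique neighbors used in \cite{SSS1,SSS2}.

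\begin{lem}\label{lem:graph}
There is $b>0$ such that, for all small $\delta$, the following holds with high probability. Let $1\le s=|S|\le\delta n$ and $L=L(s)$. Then either $S$ has at least $s/L$ sources of size at most $L$, or at least $s/L$ of its vertices have a private row.
\end{lem}
\begin{proof}
If $s\le L$, any one source gives the first alternative. So we may assume that $s>L$, and hence that $s\ge\log n$.

\emph{Step 1: a branching process.} Let $p_{ji}=\P(j\to i)$ and $m_j=\sum_ip_{ji}\le2c$. Consider the process with types in $[n]$ in which an individual of type $j$ has Poisson$(p_{ji})$ children of type $i$, independently for each $i$. Give type $i$ the weight $\phi(i/n)$, and explore one individual at a time, replacing it by its children. By \eqref{eq:phi} and $\bar c>1$, the change $\Xi$ in total weight has conditional mean at least $c'$. It is bounded below and has bounded second moment. Hence $\E e^{-t\Xi}\le e^{-a}$ for some constants $t,a>0$, whatever the type explored. From any set of roots, the total population therefore equals $s$ with probability at most $e^{-as}$. In particular,
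\begin{equation}\label{eq:forest}
\sum_{\mathcal T}\ \prod_{(j\to i)\in\mathcal T}p_{ji}\prod_{j\in\mathcal T}e^{-m_j}\le e^{-as},
\end{equation}
where $\mathcal T$ runs over the forests with $s$ vertices in $[n]$ that have the given roots and are directed away from them.

\emph{Step 2: a counterexample emits few strong arrows.} Fix a small $\alpha>0$. If $\delta$ is small, then with high probability every set of $k\le2\delta n$ vertices contains fewer than $(1+\alpha/8)k$ open pairs. Indeed, the union bound is $\sum_k(en/k)^k(Ck/n)^{(1+\alpha/8)k}=o(1)$. Assume this property, and take $\delta$ so small that $L\ge8/\alpha$.

Suppose that $S$ violates both alternatives. It then has at most $2s/L$ sources, so it is spanned by a forest $\mathcal T$ of arrows with at most $2s/L$ roots. Call $i\notin S$ \emph{shared} if it receives at least two arrows from $S$. Suppose more than $\alpha s$ vertices of $S$ send an arrow to a shared index. Choose one such index for each of them, obtaining a set $I$ with $|I|\le s$. The number of arrows from $S$ to $I$ is at least $\max(2|I|,\alpha s)\ge|I|+\alpha s/2$. The number of open pairs in $S\cup I$ is then at least
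\[
s-2s/L+|I|+\alpha s/2\ge(1+\alpha/8)|S\cup I|,
\]
a contradiction. Thus at most $\alpha s+s/L\le2\alpha s$ vertices of $S$ send a strong arrow out of $S$.

\emph{Step 3: the first moment.} If $b$ and $\delta$ are small in terms of $\alpha$, a given $j\in S$ sends no strong arrow out of $S$ with probability at most $e^{-m_j+\alpha}$. These events, and the presence of the arrows of $\mathcal T$, involve distinct unordered pairs and are independent. Sum over the roots, the forest, and the at most $2\alpha s$ exceptional vertices. By \eqref{eq:forest}, the probability that the configuration of Step 2 occurs with size $s$ is at most
\[
\Big(\sum_{k\le2s/L}\binom nk\Big)\Big(\sum_{k\le2\alpha s}\binom sk\Big)e^{(1+4c)\alpha s}e^{-as}.
\]
The first factor is $\exp(O(s/\log(n/s)))$. Choosing $\alpha$, then $b$, and then $\delta$ small makes the product at most $e^{-as/2}$. Its sum over $s\ge\log n$ tends to zero.
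\end{proof}

\subsection{Proof of Lemma \ref{lem:peel}}
Call a set $U$ \emph{$L$-bad} if $|U|\le L$, it is connected by open pairs, and $B_{UU}$ has a singular value below $e^{-L^3}$. The expected number of open trees on $k$ vertices is at most $nC^k$.

Condition on a given tree with vertex set $U$, $|U|\le L$, being open. Then $\E\norm{B_{UU}}_{HS}^2\le CL$. Outside an event of probability $CLe^{-L^2}$, we have $\norm{B_{UU}}\le e^{L^2/2}$, and $z$ is at distance at least $e^{-L^2/2}$ from every eigenvalue of $(X_n)_{UU}$. In that case the least singular value of $B_{UU}$ is at least
\[
|\det B_{UU}|\,/\,\norm{B_{UU}}^{|U|-1}\ge e^{-L^3}.
\]
So the expected number of $L$-bad sets is at most $nC^Le^{-L^2}$. If $\delta$ is small, Markov's inequality shows that, with probability at least $1-\eps$, there are at most $ne^{-L}$ such sets for every integer $L\ge\log^2(1/\delta)$. Assume this and the conclusion of Lemma \ref{lem:graph}.

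Let $|S|=s\le\delta n$ and $L=L(s)$, so that $ne^{-L}\le s/(2L)$. In the first alternative of Lemma \ref{lem:graph}, let $S^\circ$ be the union of the sources of size at most $L$ that are not $L$-bad. There are at least $s/(2L)$ of them. For each such source $U$ and each $v\in\C^S$, we have $(Bv)_U=B_{UU}v_U$. The sources are disjoint, so summing squares gives the required inequality.

In the second alternative, let $S^\circ$ be the set of vertices with a private row. These rows are distinct and lie in $V$. Hence $\norm{v_{S^\circ}}\le b^{-1}\norm{(Bv)_V}$ for $v\in\C^S$, and $b^{-1}\le e^{L^3}$ when $\delta$ is small. \qed

\appendix

\section{Proof of Lemma \ref{lem:LO}}\label{app}

Kleitman's theorem \cite{Kleitman} states that, for $m$ vectors of norm at least $1$ in a Euclidean space, at most $\binom m{\lfloor m/2\rfloor}$ of the $2^m$ subset sums lie in any open ball of radius $1/2$. We use a standard consequence. Let $Z_i$ be independent random vectors with independent copies $Z_i'$, and suppose that $\P(\norm{Z_i-Z_i'}\ge t)\ge\kappa$ for at least $m$ indices. Then
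\begin{equation}\label{eq:KR}
\sup_w\P\Big(\Big\|w+\sum_iZ_i\Big\|<t/2\Big)\le C(\kappa m)^{-1/2}.
\end{equation}
Indeed, condition on the unordered pairs $\{Z_i,Z_i'\}$. Except with probability $4/(\kappa m)$, at least $\kappa m/2$ of them are separated by $t$. Apply Kleitman's theorem to the choices within those pairs.

We may assume that $qK$ is large. For (i), the number of $i\in N$ with $\norm{a_i}\ge1$ is hypergeometric. It is at least $qK/2$ except with probability $4/(qK)$. Given $N$, apply \eqref{eq:nondeg} and \eqref{eq:KR}.

For (ii), split $N$ uniformly into sets $N_1,N_2$ of sizes $\lfloor K/2\rfloor$ and $\lceil K/2\rceil$. Let $Q=x^\T Gy+f(x,y)$. Let $Q'$ be its value after replacing the pairs $(x_j,y_j)$, $j\in N_2$, by independent copies $(x_j',y_j')$. By Cauchy--Schwarz,
\[
\P(|Q|<\kappa^2/8)^2\le\P(|Q-Q'|<\kappa^2/4).
\]
The terms involving only $N_1$ cancel, so
\[
Q-Q'=\alpha_0+\sum_{i\in N_1}(\alpha_ix_i+\alpha_i'y_i),\qquad\alpha_i=\sum_{j\in N_2}G_{ij}(y_j-y_j'),
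\]
where none of the coefficients depends on the variables indexed by $N_1$.

Call $i\in R$ \emph{heavy} if $|G_{ij}|\ge1$ for at least $q|R|/2$ indices $j\ne i$. At least $q|R|/2$ indices are heavy. The number of heavy indices in $N_1$ thus has mean $m\ge qK/6$, and it is at least $m/2$ except with probability $4/m$. Given that a heavy index $i$ lies in $N_1$, the set $N_2$ is uniform in $R\setminus\{i\}$. By (i), the conditional probability that $|\alpha_i|<\kappa/2$ is then at most $C(qK)^{-1/2}$. By Markov's inequality, outside an event of probability $C(qK)^{-1/2}$ there are at least $m/4$ indices $i\in N_1$ with $|\alpha_i|\ge\kappa/2$.

Condition on the sets and the coefficients, and apply \eqref{eq:nondeg} and \eqref{eq:KR} with $t=\kappa^2/2$. This gives $\P(|Q-Q'|<\kappa^2/4)\le C(qK)^{-1/2}$, which proves (ii). \qed

\end{document}
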